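\documentclass[a4paper,11pt]{amsart}
\usepackage[a4paper,centering]{geometry}
\usepackage{amssymb}
\usepackage[arrow,matrix]{xy}

\title{Exchange matrices that have no additive categorification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mat}{Mat}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{cor*}{Corollary}

\theoremstyle{definition}
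\newtheorem*{defn*}{Definition}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that additive categorification does not extend to all
skew-symmetrizable cluster algebras. There is a $6\times 6$ exchange matrix
whose mutations cannot be realized by rigid objects and exchange triangles over
any field, even if loops and infinite-dimensional morphism spaces are allowed.
We also show that not every skew-symmetrizable matrix has a species with a
non-degenerate potential.

The size six is optimal. Using non-commutative division algebras, we realize
every skew-symmetrizable matrix of size at most five in the cluster category of
a species with potential. Finally, we determine the sets of symmetrizer values
for which all matrices can be realized.
\end{abstract}

\maketitle

\section{Introduction}

An additive categorification of a cluster algebra replaces its clusters by rigid
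objects of a triangulated category, and its exchange relations by pairs of
triangles. For a skew-symmetric exchange matrix such a category always exists.
Derksen, Weyman and Zelevinsky~\cite{DWZ} proved that the corresponding quiver
has a non-degenerate potential over $\bC$, and the cluster category of
Amiot~\cite{Amiot} then has the required properties, by the work of Keller and
Yang~\cite{KY} and Plamondon~\cite{Pla}.

Cluster algebras are defined for all skew-symmetrizable matrices, and there are
two ways for a category to produce a matrix that is not skew-symmetric. The
first is to let the residue algebras of the indecomposable objects vary. This
leads to species with potentials, and it is closely related to the constructions
of Demonet~\cite{Dem1,Dem2} with group actions. Non-degenerate potentials on
species are known to exist when the symmetrizer has pairwise coprime
entries~\cite{LZ}, for matrices coming from orbifolds~\cite{GL1,GL2}, under a
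divisibility condition~\cite{LA}, and for matrices built by triangular
extensions and mutations~\cite{Fei}. The second way is to allow loops, as in the
work of Buan, Marsh and Vatne~\cite{BMV} and in Ladkani's cluster category of
type $G_2$~\cite{Lad}, where the entry $3$ comes from a loop $\beta$ with
$\beta^3=0$.

One would like to know whether these methods, or some combination of them, can
reach every skew-symmetrizable matrix. For species this is
\cite[Question~2.23]{GL1}. Geuenich and Labardini-Fragoso found a matrix for
which species over cyclic Galois extensions do not suffice~\cite{GL1}, but their
example leaves room for other division algebras and for loops. In fact we will
see that it can be categorified. In this paper we answer the general question in
the negative, and we find the exact size at which the failure begins.

\subsection{Realizations}

Let $B=(b_{ij})$ be an integer $n\times n$ matrix with \emph{symmetrizer}
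$(d_1,\dots,d_n)$, that is, the $d_i$ are positive integers and
$d_ib_{ij}=-d_jb_{ji}$. We call $d_i$ the \emph{weight} of $i$. We write
$i\to j$ if $b_{ij}>0$, and set $[b]_+=\max(b,0)$. Iterated mutation of $B$
attaches a matrix $B^t=(b^t_{ij})$ to each vertex $t$ of the $n$-regular tree
whose edges are labeled by $1,\dots,n$.

The following definition keeps only those axioms of a cluster
structure~\cite{BIRS,BMV,Ngu} that are needed to read off the matrices.

\begin{defn*}
A \emph{realization} of $B$ in a triangulated category $\cC$ is a family of
objects $T_1^t,\dots,T_n^t$, for $t$ in the tree, with the following properties.
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item
For each $t$ the objects $T_i^t$ are pairwise non-isomorphic, they have local
endomorphism rings, and $\Hom(T_i^t,\Sigma T_j^t)=0$ for all $i,j$.
\item
If $t$ and $t'$ are joined by an edge labeled $k$, then $T_i^t=T_i^{t'}$ for
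$i\neq k$, and there are triangles
\[
T_k^{t'}\to\bigoplus_i (T_i^t)^{[b^t_{ik}]_+}\to T_k^t\to\Sigma T_k^{t'},
\qquad
T_k^{t}\to\bigoplus_i (T_i^t)^{[-b^t_{ik}]_+}\to T_k^{t'}\to\Sigma T_k^{t}.
\]
\end{enumerate}
It is a realization \emph{over a field $K$} if $\cC$ is $K$-linear and the
division algebras $\End(T_i^t)/\rad$ are finite-dimensional over $K$. It has
\emph{no loops} if every non-invertible endomorphism of $T_i^t$ factors through
a sum of objects $T_j^t$ with $j\neq i$.
\end{defn*}

We do not ask $\cC$ to be $\Hom$-finite, $2$-Calabi--Yau or algebraic, and we do
not ask $\bigoplus_i T_i^t$ to be cluster-tilting. A cluster structure on a
Frobenius category gives a realization in its stable category. Our main result
is the following.

\begin{theorem}\label{t:main}
Every skew-symmetrizable $n\times n$ matrix has a realization over some field if
and only if $n\leq 5$.
\end{theorem}

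The two directions follow from Theorems~\ref{t:six} and~\ref{t:exist} below.

\subsection{The example}

Call an arrow $i\to j$ \emph{minimal} if $d_ib_{ij}=\lcm(d_i,d_j)$. Give the
vertices of the quiver below the weights $(6,3,6,2,1,3)$, and let $B_6$ be the
matrix for which all of its arrows are minimal:
\[
\vcenter{\xymatrix@=1.8pc{
3 \ar[d] & 2 \ar[l] \ar[r] & 5 \ar[d] \\
4 \ar[r] & 1 \ar[u] & 6 \ar[l]
}}
\qquad\qquad
B_6=\begin{pmatrix}
0&1&0&-1&0&-1\\
-2&0&2&0&1&0\\
0&-1&0&1&0&0\\
3&0&-3&0&0&0\\
0&-3&0&0&0&3\\
2&0&0&0&-1&0
\end{pmatrix}.
\]
Let $B_4$ be its principal submatrix on the indices $1,2,3,4$.

\begin{theorem}\label{t:six}
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item
A skew-symmetrizable matrix having $B_6$ as a principal submatrix has no
realization over any field.
\item
In any realization of $B_4$ over a field $K$, the algebras $\End(T_1^t)/\rad$
are non-commutative. In particular, there is no such realization if $K$ is
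finite or algebraically closed.
\end{enumerate}
\end{theorem}

By part~(b), the use of loops over an algebraically closed field, which works
for $G_2$, already fails for $n=4$.

\subsection{Species over non-commutative division algebras}

Let $\bK$ be the field of rational functions over $\bC$ in countably many
variables.

\begin{theorem}\label{t:exist}
Let $B$ have a symmetrizer $(d_i)$ such that, for each prime $p$, no three of
the $d_i$ have the same odd $p$-adic valuation. Then there is a species with
potential over $\bK$, with division algebras of dimensions $d_i$, whose cluster
category contains a realization of $B$ over $\bK$ without loops. After a finite
extension of $\bK$, its Ginzburg dg-algebra is Morita equivalent to that of a
non-degenerate quiver with potential.

Every skew-symmetrizable matrix of size at most $5$ has such a symmetrizer.
\end{theorem}

The hypothesis holds in any size when the $d_i$ are pairwise coprime, which is
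the case treated in~\cite{LZ} over other fields. It also holds when the $d_i$
are squares. If only the values of the symmetrizer are prescribed, this last
case is the only one in which all matrices can be realized.

\begin{theorem}\label{t:values}
Let $\cW$ be a non-empty set of positive integers, and consider all matrices
that have a symmetrizer with entries in $\cW$.
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item
Each of them has a realization over some field if and only if the ratio of any
two elements of $\cW$ is the square of a rational number.
\item
Each of them has a realization over an algebraically closed field if and only if
$\cW$ has one element.
\item
For $\cW=\{1,2\}$ one of them, a $10\times10$ matrix $B_{10}$, has no
realization in any triangulated category at all.
\end{enumerate}
\end{theorem}

In the theories of species with potentials, a mutation at $k$ changes the
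underlying species in three steps. It adds the tensor products along the paths
through $k$, it dualizes the bimodules incident to $k$, and it deletes pairs of
mutually dual direct summands. The potential is non-degenerate if no $2$-cycles
remain after any sequence of mutations. The next statement holds for every
notion of mutation of this form, so it answers \cite[Question~2.23]{GL1}
negatively.

\begin{cor*}
No species for $B_6$ over finite-dimensional division algebras, and no species
for $B_{10}$ over arbitrary division rings, has a non-degenerate potential.
\end{cor*}

\subsection{Remarks}

\begin{remark}
The obstruction comes from the fact that the dimension of a division algebra
over its center is a square. We first show that the entry $b_{21}=-2$ of $B_6$
cannot be produced by loops, so that the residue algebra at $1$ has twice the
dimension of the one at $2$. The left square then forces the center at $1$ to be
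at most as large as the center at $2$, and the right square forces the opposite
inequality.
\end{remark}

\begin{remark}
Up to relabeling, $B_4$ is the example of Geuenich and Labardini-Fragoso
mentioned above. Its transpose belongs to the family of matrices without global
unfoldings due to Speyer and Zelevinsky, see~\cite[\S14]{LZ}.
Theorems~\ref{t:six} and~\ref{t:exist} show that $B_4$ can be realized, and that
non-commutative division algebras are necessary for this.
\end{remark}

\begin{remark}
Bimodules over local algebras that are free on both sides were used by Geiss,
Leclerc and Schr\"oer~\cite{GLS} to model symmetrizable Cartan matrices.
Lemma~\ref{l:free} shows that they are present in every realization. The passage
from a species to a quiver by extension of scalars is classical. The
multiplicities that appear for non-commutative division algebras play the role
of the weights in the weighted unfoldings of Duffield and Tumarkin~\cite{DT}.
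Sign coherence of the types of arrows, which we verify in Lemma~\ref{l:balanced},
is used as a criterion for non-degeneracy by Fei~\cite{Fei}.
\end{remark}

\begin{remark}
Constructions by folding relate the cluster algebra of $B$ to exchange triangles
governed by $-B^T$. Replacing $B$ by $-B^T$ does not remove the obstruction. The
family of matrices used for Theorem~\ref{t:values} is closed under this
operation, and $-B_6^T$ has no realization without loops over any field
(see Section~\ref{s:cor}).
\end{remark}

\begin{remark}
As in the skew-symmetric case, the categories in Theorem~\ref{t:exist} need not
be $\Hom$-finite. That theorem concerns objects and exchange triangles, and we
do not construct cluster characters. We do not know whether its hypothesis, up
to rescaling, is necessary for all matrices with a given symmetrizer to be
realizable. Nor do we know the smallest size in Theorem~\ref{t:values}(c), which
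lies between $6$ and $10$.
\end{remark}

\section{The proofs}

\subsection{The bimodules of a realization}

Fix a realization of $B$ in an arbitrary triangulated category. We work at a
vertex $t$ of the tree and omit the superscript. A prime refers to the neighbor
of $t$ in direction $k$, and we write
\begin{equation}\label{e:tri}
T_k'\xrightarrow{u}E\xrightarrow{v}T_k\xrightarrow{w}\Sigma T_k'
\end{equation}
for the first exchange triangle. For a set $I$ of indices, let $[I]$ be the
ideal of morphisms that factor through a finite sum of objects $T_l$ with
$l\in I$. We use the abbreviations $[\neq i]$ and $[\neq i,k]$ for the ideals of
the complements of $\{i\}$ and $\{i,k\}$. Rigidity gives the usual approximation
property.
\begin{itemize}
\item[(A)]
Let $i\neq k$. Every morphism $T_i\to T_k$ factors through $v$, and hence lies
in $[\{l: l\to k\}]$. Every morphism $T_k\to T_i$ factors through the first map
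of the second exchange triangle, and hence lies in $[\{l:k\to l\}]$.
\end{itemize}
For $i\neq k$ we put
\[
H_i=\End(T_i)/[\neq i],\qquad M_{ki}=\Hom(T_i,T_k)/[\neq i,k].
\]
The $T_l$ are pairwise non-isomorphic, so $H_i$ is a local ring with the same
residue ring as $\End(T_i)$.

\begin{lemma}\label{l:free}
Let $i\neq k$.
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item
We have $H_i=\End(T_i)/[\neq i,k]$. Hence $M_{ki}$ is an $H_k$-$H_i$-bimodule,
and $H_i'=H_i$ as quotients of $\End(T_i)$.
\item
$M_{ki}$ is free of rank $[b_{ik}]_+$ as a right module, and free of rank
$[-b_{ki}]_+$ as a left module.
\item
We have $H_k'\cong H_k$. The right $H_k$-module $\Hom_{H_i}(M_{ki},H_i)$ is free
of rank $[-b_{ki}]_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (A), if $b_{ik}\leq0$ then $\Hom(T_i,T_k)$ lies in $[\neq i,k]$. One of
$b_{ik}$, $b_{ki}$ is non-positive, so every composition $T_i\to T_k\to T_i$
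lies in $[\neq i,k]$. This proves (a). It also shows that the statements on
$M_{ki}$ are trivial unless $b=b_{ik}>0$, which we assume when proving them.

Modulo $[\neq i,k]$ we have $E\cong T_i^b$, and $v$ induces a map
$H_i^b\to M_{ki}$, which is surjective by (A). Let $f\colon T_i\to E$ satisfy
$vf\in[\neq i,k]$. By (A) we have $vf=vf_0$ with $f_0\in[\neq i,k]$. Then
$f-f_0=ug$ for some $g\colon T_i\to T_k'$, and $g\in[\neq i,k]$ because
$b'_{ik}<0$. Thus the map is injective. The dual argument, applied to the second
exchange triangle for $T_i$, completes the proof of (b).

Consider the ring of endomorphisms $(f',g,f)$ of the triangle~\eqref{e:tri}. By
(A), applied at both ends of the edge, it surjects onto $\End(T_k)$ and onto
$\End(T_k')$, and
\[
f\in[\neq k]\iff wf=0\iff(\Sigma f')w=0\iff f'\in[\neq k].
\]
This gives an isomorphism $H_k\cong H_k'$. Now work modulo $[\neq i,k]$. By the
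proof of (b), the maps $v$ and $u$ identify $M_{ki}$ with $\Hom(T_i,E)$ and
$M'_{ik}$ with $\Hom(E,T_i)$. Both $f$ and $f'$ then act by composition with
$g$. Therefore $\Hom_{H_i}(M_{ki},H_i)\cong M'_{ik}$ as right $H_k$-modules, and
the latter is free of rank $b'_{ki}=-b_{ki}$ by (b).
\end{proof}

In particular, $H_i$ does not depend on $t$ up to isomorphism. We denote its
residue ring by $D_i$, and the center of $D_i$ by $Z_i$.

The next lemma lifts the mutation rule from matrices to bimodules. Let $a\neq c$
be indices, and let $I$ be a set of further indices such that
\[
c\to j\to a\quad\text{and}\quad b_{jj'}=0\qquad\text{for all }j,j'\in I.
\]
The bimodule $U_j=M_{aj}\otimes_{H_j}M_{jc}$ is free of rank $r_j=b_{cj}b_{ja}$
on the right. For $S\subseteq I$, let $t_S$ be obtained from $t$ by mutating
once at each element of $S$, in some order. Then
$b^{t_S}_{ca}=b_{ca}+\sum_{j\in S}r_j$.

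\begin{lemma}\label{l:paths}
There are an $H_a$-$H_c$-bimodule $N$ and bimodule maps $U_j\to N$ $(j\in I)$
which give an exact sequence
\[
0\to\bigoplus_{j\in I\setminus S}U_j\to N\to M^{t_S}_{ac}\to0
\]
for every $S\subseteq I$ such that $b^{t_S}_{ca}\geq0$.
\end{lemma}

\begin{proof}
Let $O$ be the complement of $I\cup\{a,c\}$. Let $\mathfrak a$ and $\mathfrak c$
be the kernels of $\End(T_a)\to H_a$ and $\End(T_c)\to H_c$. By
Lemma~\ref{l:free}(a) they are the same at all the vertices $t_S$. Let $N$ be
the quotient of $\Hom(T_c,T_a)$ by
\[
[O]+\mathfrak a\Hom(T_c,T_a)+\Hom(T_c,T_a)\mathfrak c .
\]

We claim that composition induces a map $U_j\to N$. Let $g\colon T_j\to T_a$ be
arbitrary, and let $f\colon T_c\to T_j$ lie in $[\neq c,j]$. An arrow starting
in $I$ ends in $O\cup\{a\}$, so $f\in[O\cup\{a\}]$ by (A). Hence $gf$ lies in
$[O]+\mathfrak a\Hom(T_c,T_a)$. The case $g\in[\neq j,a]$ is dual, and the claim
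follows.

By Lemma~\ref{l:free}(a), $M^{t_S}_{ac}$ is the quotient of $N$ by the morphisms
that factor through the objects $T_j^{t_S}$, $j\in I$. For $j\notin S$ these
morphisms form the image of $U_j$. For $j\in S$, an arrow of $B^{t_S}$ ending at
$j$ starts in $O\cup\{a\}$, so these morphisms vanish in $N$ as above. This
proves exactness except on the left.

Taking $S=I$ gives $N=M_{ac}^{t_I}$. If $b_{ca}^{t_S}\geq0$, then by
Lemma~\ref{l:free}(b) the kernel of $N\to M_{ac}^{t_S}$ is a free right module
of rank $\sum_{j\notin S}r_j$. Over a local ring, a surjection between free
modules of the same finite rank is bijective.
\end{proof}

We write $J$ for the radical of any of the local rings that occur. A bimodule
$\Theta$ over two local rings is called \emph{invertible} if it is free of rank
one on both sides. Then $J\Theta=\Theta J$, since both are the largest proper
sub-bimodule. Any element outside $J\Theta$ is a basis on both sides, and so it
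determines an isomorphism between the two rings.

\subsection{Bimodules of prime rank}

In this section and the next, all rings are local $K$-algebras with
finite-dimensional residue algebras, $K$ acts centrally on bimodules, and $\dim$
means dimension over $K$. We write $\ol R=R/J$, and $\ol X=X/(JX+XJ)$ for a
bimodule $X$.

Let $X$ be an $R$-$F$-bimodule that is free of rank $1$ on the left and free of
prime rank $p$ on the right. Then $X=R$, with $F$ acting through an embedding
$F\subseteq R$. As $XJ\neq X$, the radical of $F$ lies in that of $R$. The
$R$-module $X/XJ$ has dimension $p\dim\ol F$, so its length $e$ satisfies
$e\,[\ol R:\ol F]=p$. There are thus two cases.
\begin{itemize}
\item $X$ is \emph{unramified}: $[\ol R:\ol F]=p$ and $JX=XJ$.
\item $X$ is \emph{ramified}: $\ol F=\ol R$, and $X/XJ$ is a cyclic $R$-module
of length $p$.
\end{itemize}
We use the same terms when left and right are interchanged. Which case occurs
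depends only on whether $\dim\ol R=\dim\ol F$.

\begin{lemma}\label{l:socle}
Let $X=R$ be ramified, and assume that $X^\vee=\Hom_F(X,F)$ is a free right
$R$-module of rank one. If $W$ is a left $F$-module of finite length, then
$\soc(X\otimes_FW)$ and $\soc W$ have the same length.
\end{lemma}

\begin{proof}
We have $X\otimes_FW\cong\Hom_F(X^\vee,W)$, and hence
\[
\Hom_R(\ol R,X\otimes_FW)\cong\Hom_F(X^\vee\otimes_R\ol R,W).
\]
The $F$-module $X^\vee\otimes_R\ol R$ has dimension $\dim\ol R=\dim\ol F$, so it
is simple. Now compare the dimensions of the two sides.
\end{proof}

Let $D$, $D'$, $D''$ be finite-dimensional division algebras, and let $U\neq 0$
be a $D$-$D''$-bimodule. We say that $\lambda\in Z(D)$ is \emph{movable} on $U$
if there is $\lambda'\in Z(D'')$ such that $\lambda u=u\lambda'$ for all
$u\in U$. The movable elements form a subfield of $Z(D)$ containing $K$. They
remain movable on non-zero sub-bimodules and quotients of $U$.

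\begin{lemma}\label{l:center}
Let $X$ be a $D$-$D'$-bimodule and $Y$ a $D'$-$D''$-bimodule, both non-zero and
finite-dimensional.
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item
Suppose that $X$ has rank $1$ on one side and prime rank $p$ on the other. Then
one of the fields $Z(D)$, $Z(D')$ embeds in the other as a subfield of index
$p$, in such a way that its two actions on $X$ agree.
\item
If every element of $Z(D)$ is movable on $X\otimes_{D'}Y$, then
$\dim Z(D)\leq\dim Z(D')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By symmetry we may assume that $X=D\supseteq D'$ and $[D:D']=p$. If
$Z(D)\not\subseteq D'$, then $D=D'Z(D)$ because $p$ is prime. So
$Z(D')\subseteq Z(D)$, and the simple algebra $D'\otimes_{Z(D')}Z(D)$ maps
isomorphically onto $D$. Thus $[Z(D):Z(D')]=p$.

If $Z(D)\subseteq D'$, then $Z(D)\subseteq Z(D')$. The centralizer of $Z(D')$ in
$D$ contains $D'$ and has index $[Z(D'):Z(D)]$ in $D$, so this number divides
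$p$. It is not $1$, since $p$ is not a ratio of squares. In both cases the
smaller center is central in $D$, so its two actions agree.

(b) The algebras $\End_{D'}(X)$ and $\End_{D'}(Y)$ are central simple over
$Z(D')$. Their tensor product over $Z(D')$ is simple, so it acts faithfully on
$X\otimes_{D'}Y$. For $\lambda\in Z(D)$ we therefore have
$\lambda\otimes1=1\otimes\lambda'$ in this tensor product. It follows that
$\lambda$ acts on $X$ as a scalar from $Z(D')$, and we obtain a $K$-algebra
homomorphism $Z(D)\to Z(D')$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:six}}

\begin{prop}\label{p:square}
Let $B$ have a realization over $K$. Suppose that $a\to x\to c\to z\to a$ are
minimal arrows of $B$, that $b_{ac}=b_{xz}=0$, and that $(d_a,d_x,d_c,d_z)$ is
proportional to $(6,3,6,2)$ or to $(3,6,3,1)$. Then
\[
D_a\cong D_c\qquad\text{and}\qquad\dim Z_a\leq\dim Z_x.
\]
In the case $(6,3,6,2)$ we also have $\dim D_a=2\dim D_x$.
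\end{prop}

\begin{proof}
\emph{Step 1: an exact sequence.}
We mutate at $x$ and work at the resulting vertex of the tree. There we have
$c\to x\to a$, $c\to z\to a$, $b_{xz}=0$ and $b_{ca}=-2$, with $r_x=2$ and
$r_z=3$. Put
\begin{gather*}
R=H_a,\qquad F=H_x,\qquad G=H_z,\\
X=M_{ax},\qquad Y=M_{xc},\qquad X'=M_{az},\qquad Y'=M_{zc}.
\end{gather*}
The left and right ranks are $(1,3)$ for $X'$ and $(3,1)$ for $Y'$. In the case
$(6,3,6,2)$ they are $(1,2)$ for $X$ and $(2,1)$ for $Y$, and in the other case
these two pairs are interchanged.

Apply Lemma~\ref{l:paths} with $I=\{x,z\}$. The choice $S=\{x\}$ gives
$N\cong U_z$, and then $S=\{z\}$ gives an exact sequence
\begin{equation}\label{e:ses}
0\to X\otimes_FY\to X'\otimes_GY'\to\Theta\to0
\end{equation}
with $\Theta$ invertible. It splits as a sequence of right modules. We obtain
$H_a\cong H_c$ and $D_a\cong D_c$. Consequently $X$ is ramified if and only if
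$Y$ is, and the same holds for $X'$ and $Y'$.

Choose a basis element $\xi$ of $X'$ over $R$ and a basis element $\eta$ of $Y'$
over $H_c$. The image of $\xi\otimes\eta$ generates the bimodule $\Theta$, so it
is a basis on both sides. We use it to identify $H_c$ with $R$. The two
embeddings $G\subseteq R$ given by $\xi$ and $\eta$ then coincide, and the
surjection in~\eqref{e:ses} is the multiplication $R\otimes_GR\to R$. Hence for
every left $R$-module $W$ there is an exact sequence
\begin{equation}\label{e:W}
0\to X\otimes_FY\otimes_RW\to R\otimes_GW\to W\to0.
\end{equation}

Suppose for a moment that $X'$ is ramified. Then $V=R\otimes_G\ol G$ is cyclic
of length $3$, and it has a simple socle by Lemmas~\ref{l:free}(c)
and~\ref{l:socle}. So $V$ is uniserial. Taking $W=\ol R$ in~\eqref{e:W} gives
$X\otimes_FY\otimes_R\ol R\cong JV$, which is not semisimple.

\emph{Step 2: if $X$ is unramified, then so is $X'$.}
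Indeed, in this case $JX=XJ$ and $JY=YJ$, so $X\otimes_FY\otimes_R\ol R$ is
annihilated by $J$. We have just seen that this is impossible when $X'$ is
ramified.

\emph{Step 3: in the case $(6,3,6,2)$, the bimodule $X$ is unramified.}
Suppose that it is ramified. Then $\ol F=\ol R$, and $Y$ is free of rank one on
the right, so the functor $Y\otimes_R-$ preserves lengths. Thus
\[
P=X\otimes_FY\otimes_R\ol R\cong X\otimes_F\ol F
\]
is cyclic of length $2$, and so it is not semisimple. By~\eqref{e:W} it embeds
in $R\otimes_G\ol R$, which would be semisimple if $X'$ were unramified. Hence
$X'$ is ramified, and $V$ is uniserial of length $3$.

Let $W=V/\soc V$, a uniserial module of length $2$. The radical of $G$
annihilates both $\soc W$ and the generator $1\otimes 1$ of $W$. These generate
$W$ over $G$, because $\ol G=\ol R$. So $W\cong\ol G^{\,2}$ as a $G$-module,
and~\eqref{e:W} becomes
\[
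0\to C\to V\oplus V\to W\to0,\qquad C=X\otimes_F(Y\otimes_RW).
\]
Since $J^2W=0$, the module $C$ contains $J^2(V\oplus V)=\soc(V\oplus V)$. So
$\soc C$ has length $2$. By Lemmas~\ref{l:free}(c) and~\ref{l:socle}, the socle
of $Y\otimes_RW$ also has length $2$, which means that $Y\otimes_RW$ is
semisimple. Thus $C\cong P\oplus P$, and $J^2C=0$.

It follows that $C\subseteq J(V\oplus V)$. Both modules have length $4$, so they
are equal and $W$ is semisimple. This is a contradiction. Therefore $X$ is
unramified and $\dim D_a=2\dim D_x$.

\emph{Step 4: the centers.}
If $X$ is ramified, then $D_a\cong D_x$ and there is nothing to prove. Otherwise
all four bimodules are unramified by Step~2. Tensoring~\eqref{e:ses} on the
right with $D_c$ gives an exact sequence of $D_a$-$D_c$-bimodules
\begin{equation}\label{e:bar}
0\to\ol U_x\to\ol U_z\to\ol\Theta\to0,\qquad
\ol U_x=\ol X\otimes_{D_x}\ol Y,\quad
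\ol U_z=\ol{X'}\otimes_{D_z}\ol{Y'}.
\end{equation}

We claim that the elements movable on $\ol U_z$ form a subfield of index $1$ or
$3$ in $Z_a$. Apply Lemma~\ref{l:center}(a) to $\ol{X'}$ and $\ol{Y'}$, and
recall that $Z_a\cong Z_c$. If $\dim Z_z<\dim Z_a$, then $Z_z$ embeds in $Z_a$
and in $Z_c$. Its image in $Z_a$ has index $3$ and consists of movable elements.
Otherwise $Z_a$ and $Z_c$ embed in $Z_z$. Given $\lambda\in Z_a$, choose
$\lambda'\in Z_c$ that acts on $\ol\Theta$ in the same way as $\lambda$. The map
$u\mapsto\lambda u-u\lambda'$ on $\ol U_z$ is then multiplication, in the middle
of the tensor product, by an element of the field $Z_z$. It is not surjective,
since its image lies in $\ol U_x$. So it is zero, and $\lambda$ is movable. This
proves the claim.

Now suppose that $\dim Z_a>\dim Z_x$. By Lemma~\ref{l:center}(a), the image of
$Z_x$ in $Z_a$ has index $2$ and consists of elements movable on $\ol U_x$. By
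the claim, the index in $Z_a$ of the field of all elements movable on $\ol U_x$
divides $3$ as well as $2$. So this field is $Z_a$, and Lemma~\ref{l:center}(b)
gives $\dim Z_a\leq\dim Z_x$, a contradiction.
\end{proof}

To prove the theorem, apply the proposition to $(a,x,c,z)=(1,2,3,4)$. We get
\[
\dim D_1=2\dim D_2,\qquad\dim Z_1\leq\dim Z_2.
\]
Hence $\dim Z_1<\dim D_1$, which proves part~(b). For part~(a), apply it also to
$(a,x,c,z)=(6,1,2,5)$. This gives $\dim Z_2=\dim Z_6\leq\dim Z_1$. Therefore
$\dim Z_1=\dim Z_2$, and
\[
[D_1:Z_1]=2\,[D_2:Z_2].
\]
This is impossible, because $[D_1:Z_1]$ and $[D_2:Z_2]$ are squares. \qed

\subsection{Proof of Theorem~\ref{t:exist}}

We begin with the last assertion. Let $n\leq5$ and let $p$ be a prime. If more
than two of the $d_i$ have odd $p$-adic valuation, then at most two have even
valuation, and we multiply all the $d_i$ by $p$. After doing this for the
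finitely many primes that require it, we have a symmetrizer that satisfies the
hypothesis.

From now on $n$ is arbitrary, $(d_i)$ satisfies the hypothesis, and $K=\bK$.

\subsubsection*{The division algebras}

Name the variables of $K$ as $\alpha_\pi,\beta_\pi$, where $\pi=(p,s)$ runs over
the pairs of a prime and a positive integer. Let $\Pi$ be the finite set of
pairs such that $p^{2s-1}$ divides some $d_i$. For $\pi=(p,s)\in\Pi$, let
$\Delta_\pi$ be the symbol algebra with generators $\xi_\pi,\eta_\pi$ and
relations
\[
\xi_\pi^p=\alpha_\pi,\qquad\eta_\pi^p=\beta_\pi,\qquad
\xi_\pi\eta_\pi=\zeta_p\eta_\pi\xi_\pi,
\]
where $\zeta_p$ is a primitive $p$-th root of unity. The algebra
$\Delta=\bigotimes_{\pi\in\Pi}\Delta_\pi$ is a central localization of a skew
polynomial ring. It is thus a finite-dimensional domain, and all of its
subalgebras are division algebras.

For a divisor $d=\prod_pp^{a_p}$ of $\lcm(d_1,\dots,d_n)$, let
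$A(d)\subseteq\Delta$ be the subalgebra generated, for each $p$, by the first
$a_p$ terms of the sequence
\[
\xi_{p,1},\ \eta_{p,1},\ \xi_{p,2},\ \eta_{p,2},\ \dots
\]
It has dimension $d$. Put $A_i=A(d_i)$, and let $\Pi_i$ be the set of pairs
$(p,s)$ such that the $p$-adic valuation of $d_i$ equals $2s-1$. The center of
$A_i$ is $K(\xi_\pi:\pi\in\Pi_i)$. Our hypothesis says that no $\pi$ belongs to
three of the sets $\Pi_i$.

All bimodules below are finite-dimensional and $K$-central, and $M^*$ denotes
the $K$-dual of $M$. The algebra $A_j\otimes A_i^{op}$ is semisimple, and its
simple factors correspond to the factors of the tensor product of the two
centers. So a simple $A_j$-$A_i$-bimodule is determined by its \emph{type},
which is the family of $p$-th roots of unity
$(\omega_\pi)_{\pi\in\Pi_i\cap\Pi_j}$ such that $\xi_\pi m=\omega_\pi m\xi_\pi$
for all its elements $m$.

Let $g_\pi$ be the automorphism of $\Delta$ that multiplies $\xi_\pi$ by
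$\zeta_p$ and fixes the other generators. It preserves each $A_i$. Twisting the
right action by $g_\pi$ multiplies $\omega_\pi$ by $\zeta_p^{-1}$ if
$\pi\in\Pi_i\cap\Pi_j$, and leaves the type unchanged otherwise. Hence the
$g_\pi$ with $\pi\in\Pi_i\cap\Pi_j$ permute the simple bimodules transitively.
The dimension of any bimodule is divisible by $\lcm(d_i,d_j)$, so the bimodule
$A(\lcm(d_i,d_j))$ is simple. Therefore all simple bimodules have dimension
$\lcm(d_i,d_j)$.

\subsubsection*{Balanced species}

A \emph{species for $B$} will be a family of $A_j$-$A_i$-bimodules $M_{ji}$ with
$\dim M_{ji}=d_i[b_{ij}]_+$. We call it \emph{balanced} if, in each $M_{ji}$,
the multiplicities of any two simple $A_j$-$A_i$-bimodules differ by at most
one. A balanced species exists, since $\lcm(d_i,d_j)$ divides $d_ib_{ij}$.

\begin{lemma}\label{l:balanced}
Let $(M_{ji})$ be a balanced species for $B$, and let $k$ be an index. There is
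a balanced species $(M'_{ji})$ for the mutated matrix $B'=\mu_k(B)$ such that
$M'_{ki}=M_{ik}^*$, $M'_{ik}=M_{ki}^*$, and
\begin{equation}\label{e:K0}
[M'_{ji}]-[M'^{\,*}_{ij}]=[M_{ji}]-[M_{ij}^*]+[M_{jk}\otimes_{A_k}M_{ki}]
-[(M_{ik}\otimes_{A_k}M_{kj})^*]
\end{equation}
in the Grothendieck group of $A_j$-$A_i$-bimodules whenever $i,j,k$ are
distinct.
\end{lemma}

\begin{proof}
Let $\pi\in\Pi_i\cap\Pi_j$. By hypothesis $\pi\notin\Pi_k$. So twisting the
right action by $g_\pi$ does not change the isomorphism class of $M_{ki}$, nor
that of $M_{jk}\otimes M_{ki}$. Therefore all simple bimodules occur in
$M_{jk}\otimes M_{ki}$ with the same multiplicity. The same holds for the last
term of~\eqref{e:K0}.

At most one of $M_{ji}$, $M_{ij}$ is non-zero. Hence the coefficients of the
simple bimodules in the right-hand side of~\eqref{e:K0} are integers that differ
by at most one. In particular they are all $\geq0$ or all $\leq0$. This
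determines $M'_{ji}$ and $M'_{ij}$, one of them being zero. Finally, the
dimension of the right-hand side is
\[
d_i\bigl(b_{ij}+[b_{ik}]_+[b_{kj}]_+-[-b_{ik}]_+[-b_{kj}]_+\bigr)=d_ib'_{ij}.
\qedhere
\]
\end{proof}

Fix a balanced species for $B$. The lemma gives a balanced species $(M^t_{ji})$
for each $B^t$.

The finite extension $L=K(\alpha_\pi^{1/p}:\pi=(p,s)\in\Pi)$ splits all the
$A_i$. Thus
\[
A_i\otimes L\cong\prod_{v\in V_i}\Mat_{n_i}(L)
\]
for a finite set $V_i$ and an integer $n_i$. Choose a primitive idempotent $e_v$
in each factor. Let $Q^t$ be the quiver on $\bigsqcup_iV_i$ with
\[
q^t_{uv}=\dim_Le_v(M^t_{ji}\otimes L)e_u
\]
arrows from $u\in V_i$ to $v\in V_j$. It has no arrows inside any $V_i$, and all
arrows between $V_i$ and $V_j$ point in the same direction. Dualizing a bimodule
reverses its arrows, and tensor products correspond to paths of length two. So
by~\eqref{e:K0}, if $t$ and $t'$ are joined by an edge labeled $k$, then
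$Q^{t'}$ is obtained from $Q^t$ by mutating once at each vertex of $V_k$.
Computing the dimensions of $(M^t_{ki}\otimes L)e_u$ and
$e_u(M^t_{ik}\otimes L)$ in two ways gives
\begin{equation}\label{e:count}
n_k\sum_{v\in V_k}q^t_{uv}=n_i[b^t_{ik}]_+,\qquad
n_k\sum_{v\in V_k}q^t_{vu}=n_i[-b^t_{ik}]_+\qquad(u\in V_i).
\end{equation}

\subsubsection*{The potential}

Put $A=\prod_iA_i$ and $M=\bigoplus_{i,j}M_{ji}$, and let $Q$ be the quiver at
the initial vertex of the tree. A \emph{potential} is an element of the
completed tensor algebra of $M$ over $A$, without constant term, taken modulo
the closure of the space of commutators. By Morita invariance, the potentials of
each degree form a $K$-form of the finite-dimensional $L$-space of potentials of
that degree on $Q$. We write $W_L$ for the potential on $Q$ that corresponds to
$W$.

By \cite[Corollary~7.4]{DWZ}, there is a countable family of non-zero
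polynomials in the coefficients of a potential on $Q$ such that every potential
at which none of them vanishes is non-degenerate. Express these polynomials in
coordinates given by bases of our $K$-forms. Their coefficients lie in a
countable subfield of $L$. Since $K$ is uncountable, we can choose $W$ whose
coordinates lie in $K$ and are algebraically independent over that subfield.
Then $(Q,W_L)$ is non-degenerate.

The Ginzburg dg-algebra $\Gamma$ of $(A,M,W)$ is defined as follows,
cf.~\cite{VdB}. Let $\tr\colon A\to K$ be the reduced trace, and let $(a_\nu)$,
$(a^\nu)$ be dual bases of $A$ for the trace form. The trace identifies $M^*$
with both the right and the left $A$-dual of $M$. For $\varphi\in M^*$, let
$\varphi^\sharp\colon M\to A$ be the right $A$-linear map with
$\tr\varphi^\sharp=\varphi$. Let $\gamma\in M\otimes_AM^*$ and
$\gamma'\in M^*\otimes_AM$ correspond to the identity of $M$. Then $\Gamma$ is
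the completed tensor algebra over $A$ of $M\oplus M^*\oplus A\tau$, where the
summands have degrees $0,-1,-2$ and $\tau$ commutes with $A$. The differential
is given by $dM=0$, $d\varphi=\partial_\varphi W$ and $d\tau=\gamma-\gamma'$,
where
\[
\partial_\varphi(m_1\cdots m_r)=\sum_{j=1}^r\sum_\nu
\varphi^\sharp(a_\nu m_j)\,m_{j+1}\cdots m_rm_1\cdots m_{j-1}\,a^\nu .
\]

These formulas commute with extension of scalars. Over $L$ we may take matrix
units and their transposes as the dual bases. With $e=\sum_ve_v$, the formulas
then restrict on $e(\Gamma\otimes L)e$ to those that define the complete
Ginzburg dg-algebra $\wt\Gamma$ of $(Q,W_L)$ in~\cite{KY}. The idempotent $e$ is
full in $A\otimes L$. So $d^2=0$, and $\Gamma\otimes L$ is Morita equivalent to
$\wt\Gamma$.

\subsubsection*{Descent}

Let $\cC$ be the quotient of $\per\Gamma$ by its subcategory of objects with
finite-dimensional total cohomology. This is the cluster category of $(A,M,W)$.
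Define $\wt\cC$ in the same way from $\wt\Gamma$. Extension and restriction of
scalars along the finite extension $L/K$ preserve perfect objects and
finite-dimensional cohomology, so they induce an adjoint pair between $\cC$ and
$\wt\cC$. Write $X_L$ for the extension of $X$. Its restriction is $X^{[L:K]}$,
and
\begin{equation}\label{e:hom}
\Hom_{\wt\cC}(X_L,Y_L)=\Hom_\cC(X,Y)\otimes L.
\end{equation}

We use the following known result. For a non-degenerate quiver with potential
over a field $L$, the objects $e_v\wt\Gamma$ extend to a realization of the
skew-symmetric matrix of the quiver in $\wt\cC$, without loops and with all
residue algebras equal to $L$. Indeed, \cite[Theorem~3.2 and \S4]{KY} provide the
equivalences between the cluster categories of the successive mutations, together
with both exchange triangles. By \cite[Lemma~2.9]{Pla}, each Ginzburg dg-algebra
is rigid in its cluster category and has the Jacobian algebra as its
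endomorphism algebra. The field in~\cite{Pla} is algebraically closed, but the
proof of that lemma uses only the canonical t-structure and the $3$-Calabi--Yau
property, which hold over any field \cite[Theorem~A.17]{KY}.

Replace each mutation at $k$ by the mutations at all the vertices of $V_k$. This
gives objects $\wt T^t_v$ of $\wt\cC$ whose quiver is $Q^t$. We construct
objects $T_i^t$ of $\cC$ with local endomorphism rings such that
\begin{equation}\label{e:descent}
(T_i^t)_L\cong\bigoplus_{v\in V_i}(\wt T^t_v)^{n_i},
\end{equation}
by induction on the distance from $t$ to the initial vertex. By~\eqref{e:hom},
such objects satisfy condition~(i) in the definition of a realization.

At the initial vertex we take $T_i=1_{A_i}\Gamma$. By~\eqref{e:hom}, its
endomorphism ring is $1_{A_i}H^0(\Gamma)1_{A_i}$, which is local with residue
algebra $A_i$.

Suppose that the objects $T_i=T_i^t$ have been constructed. Let $t'$ be a new
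neighbor of $t$, in direction $k$, and put $U=\bigoplus_{i\neq k}T_i$. The
module $\Hom(U,T_k)$ over the semiperfect ring $\Lambda=\End(U)$ is finitely
generated, because this is true after extension to $L$. Its projective cover
gives a minimal right $\add U$-approximation $f\colon E\to T_k$, where $E$ is a
finite sum of objects $T_i$ with $i\neq k$. Complete it to a triangle
\[
T_k'\to E\xrightarrow{f}T_k\to\Sigma T_k'.
\]
Since $\rad(\Lambda)\otimes L\subseteq\rad(\Lambda\otimes L)$, the approximation
$f_L$ is again minimal. There are no arrows inside $V_k$, so the first exchange
triangles of the $\wt T^t_v$, $v\in V_k$, also provide minimal right
$\add U_L$-approximations. By uniqueness, the extension of our triangle is the
sum of these triangles, each taken $n_k$ times. Hence $T_k'$
satisfies~\eqref{e:descent} at $t'$, and~\eqref{e:count} gives
$E\cong\bigoplus_iT_i^{[b^t_{ik}]_+}$.

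Let $h'$ be an endomorphism of $T_k'$. As $\Hom(T_k,\Sigma E)=0$, it extends to
an endomorphism $(h',g,h)$ of the triangle. If $h$ is invertible, then so is $g$
by minimality, and hence so is $h'$. One of $h$ and $1-h$ is invertible, so one
of $h'$ and $1-h'$ is invertible. Thus $\End(T_k')$ is local.

The dual construction gives a triangle
\[
T_k\to\bigoplus_iT_i^{[-b^t_{ik}]_+}\to T_k''\to\Sigma T_k
\]
in which $\End(T_k'')$ is local and $(T_k'')_L\cong(T_k')_L$. Restriction of
scalars gives $(T_k'')^{[L:K]}\cong(T_k')^{[L:K]}$. Both objects have local
endomorphism rings, so $T_k''\cong T_k'$. We put $T_k^{t'}=T_k'$, which
completes the induction.

We have obtained a realization of $B$. The realization in $\wt\cC$ has no loops,
and $Q^t$ has no arrows inside $V_i$. So (A), \eqref{e:hom}
and~\eqref{e:descent} show that $H_i\otimes L\cong\prod_{v\in V_i}\Mat_{n_i}(L)$.
Hence the local algebra $H_i$ is a division algebra of dimension $d_i$. This
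means that the realization is over $K$ and has no loops. \qed

\medskip
Theorem~\ref{t:main} follows from Theorem~\ref{t:exist} for $n\leq5$. For
$n\geq6$ it follows from Theorem~\ref{t:six}(a), applied to $B_6$ extended by
zero rows and columns.

\subsection{Proof of Theorem~\ref{t:values}}\label{s:values}

If all ratios in $\cW$ are squares, then the elements of $\cW$ have the same
square-free part. Multiplying a symmetrizer by it makes all of its entries
squares, so Theorem~\ref{t:exist} applies. If $\cW$ has one element, the
matrices are skew-symmetric and have realizations over $\bC$. It remains to
prove the negative statements.

Let $r/s\neq1$ be a ratio of two elements of $\cW$, in lowest terms, and put
$m=rs$. Take indices $a,c,j_0,\dots,j_m$ of weight $r$ and indices
$x,y,k_0,\dots,k_m$ of weight $s$. Let $B(r,s)$ be the matrix of size $2m+6$
with the minimal arrows
\[
c\to x\to a\to y,\qquad c\to j_l\to a,\qquad x\to k_l\to y\qquad(0\leq l\leq m),
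\]
with $b_{ac}=-b_{ca}=m$ and $b_{yx}=-b_{xy}=m$, and with no other non-zero
entries. A multiple of its symmetrizer has entries in $\cW$. We put
$B_{10}=B(2,1)$.

Suppose that $B(r,s)$ has a realization. Apply Lemma~\ref{l:paths} to $a$, $c$
and $I=\{x,j_0,\dots,j_m\}$. Here $r_x=m$, and the bimodules $U_{j_l}$ are
invertible. We have $b^{t_S}_{ca}=0$ for $S=\{x\}$ and for
$S=I\setminus\{x,j_l\}$. Therefore
\[
N=U_{j_0}\oplus\dots\oplus U_{j_m}\qquad\text{and}\qquad
N=U_x\oplus U_{j_l}\quad(0\leq l\leq m).
\]
So all the $U_{j_l}$ are isomorphic to $\Theta=N/U_x$, and
$U_x\cong N/U_{j_0}\cong\Theta^m$. The same argument applies to $y$, $x$ and
$\{a,k_0,\dots,k_m\}$. With $X=M_{ax}$, $Y=M_{xc}$ and $Y'=M_{ya}$, we obtain
\begin{equation}\label{e:iso}
X\otimes_{H_x}Y\cong\Theta^m,\qquad Y'\otimes_{H_a}X\cong\Theta'^{\,m}
\end{equation}
for invertible bimodules $\Theta$ and $\Theta'$.

Assume that the realization is over a field $K$. By~\eqref{e:iso}, the radical
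of $H_a$ annihilates $X\otimes(Y/YJ)$. The left $H_x$-module $Y/YJ$ is non-zero
and finite-dimensional, so it surjects onto $D_x$. Hence $X/XJ$ is annihilated
by $J$, that is, $JX\subseteq XJ$. The second isomorphism gives $XJ\subseteq JX$
in the same way. So $\ol X$ has rank $s$ over $D_a$ and rank $r$ over $D_x$,
whence
\[
\dim D_a/\dim D_x=r/s.
\]
This is impossible if $K$ is algebraically closed, which proves~(b).

The non-zero bimodule $\ol X\otimes_{D_x}\ol Y$ is a quotient of
$\ol\Theta^{\,m}$, so every element of $Z_a$ is movable on it. By
Lemma~\ref{l:center}(b) we have $\dim Z_a\leq\dim Z_x$. The second isomorphism
in~\eqref{e:iso} gives the opposite inequality. Hence
$r/s=[D_a:Z_a]/[D_x:Z_x]$ is a square, which proves~(a).

For (c), let $(r,s)=(2,1)$, and make no assumption on the category. Put $R=H_a$
and $F=H_x$. By Lemma~\ref{l:free}(b) we may write $X=R$ with $F\subseteq R$,
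and $Y'=R$ with $H_y$ acting on the left through a homomorphism $\chi$. The
second isomorphism in~\eqref{e:iso} says that there are elements $u_1,u_2\in R$
and an isomorphism $\theta\colon H_y\to F$ such that
\[
R=u_1F\oplus u_2F,\qquad\chi(h)u_i=u_i\theta(h)\quad(h\in H_y,\ i=1,2).
\]
As $R$ is local, we may assume that $u_1$ is a unit. Then $w=u_1^{-1}u_2$
commutes with $F$, and $R=F\oplus wF$. So $w$ is central in $R$.

By the first isomorphism in~\eqref{e:iso}, a central element of $R$ acts on
\[
X\otimes_FY=(1\otimes Y)\oplus(w\otimes Y)
\]
as right multiplication by an element of $H_c$. It must therefore preserve
$1\otimes Y$. But $w$ maps $1\otimes Y$ onto $w\otimes Y\neq0$, a contradiction.
\qed

\subsection{Proof of the corollary}\label{s:cor}

For a species with a non-degenerate potential, the relations between bimodules
that we used above follow directly from the mutation rule.

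Consider either square $(a,x,c,z)$ of $B_6$, and mutate first at $x$ and then at
$z$. The first mutation creates the bimodule $U_x^*$, of rank $2$, from $a$ to
$c$. In the second it must cancel against a direct summand of $U_z$, which has
rank $3$. So $U_z\cong U_x\oplus\Theta$ with $\Theta$ invertible, and we have
the sequence~\eqref{e:bar}. Step~4 in the proof of Proposition~\ref{p:square},
applied to both squares, gives $\dim Z_1=\dim Z_2$. This contradicts
$\dim D_1=2\dim D_2$.

For $B_{10}$, mutation at $x$ shows that the dual of $M_{ca}$ is isomorphic to
$U_x$. Mutation at any two of $j_0,j_1,j_2$ shows that it is also isomorphic to
the sum of the corresponding two bimodules $U_{j_l}$. These are simple, so all
three are isomorphic. This gives the first isomorphism in~\eqref{e:iso}, and the
second follows in the same way. The last two paragraphs of
Section~\ref{s:values} then yield a contradiction. \qed

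\medskip
Finally, Step~4 does not use which end of an arrow has the larger weight. In a
realization without loops the rings $H_i$ are division rings, so
Lemma~\ref{l:paths} gives~\eqref{e:bar} directly. The same argument therefore
shows that $-B_6^T$ has no realization without loops over any field.

\end{document}
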